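# Constant-Factor Tree Decompositions of Minor-Free Graphs in Linear Time via a Cut-Matching Game

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the treewidth of a minor-free graph can be approximated within a constant factor in linear time. Given a $K_h$-minor-free graph with $n$ vertices and treewidth $k$, our algorithm runs in expected time $\mathrm{poly}(h)\cdot n$, whatever the value of $k$. With high probability it returns a tree decomposition of width $\mathrm{poly}(h)\cdot k$. The main new ingredient is a cut-matching game that stops once its paths cross densely. In a minor-free graph these crossings must appear, and they remove the game's usual logarithmic loss. This gives:

1. for fixed $h$, balanced separators of size $O(k)$ in linear time, in place of the worst-case bound $O(\sqrt n)$. To our knowledge, no linear-time constant-factor approximation of treewidth was known even for planar graphs.
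2. for arbitrary graphs of treewidth $k$, a tree decomposition of width $\mathrm{poly}(k)$ in time $\mathrm{poly}(k)\cdot n$. This answers a question of Fomin, Lokshtanov, Saurabh, Pilipczuk and Wrochna.

**AI Disclosure.** This paper was written by an AI model and has not been refereed.

## 1 Introduction

A divide-and-conquer algorithm needs a separator that is small and cheap to find. A separator theorem bounds its size in the worst case, while treewidth measures how well the graph at hand can be separated.

**Separators in linear time.** Lipton and Tarjan [LT79] found separators of size $O(\sqrt n)$ in planar graphs in linear time. Alon, Seymour and Thomas [AST90] extended the size bound to $K_h$-minor-free graphs, and the optimal bound $O(h\sqrt n)$ is now known [Lin26, CLS26]. Bonnet, Korhonen, Le, Li and Masařík [BKL+26] first achieved size $\mathrm{poly}(h)\sqrt n$ in linear time. Le and Spalding-Jamieson [LS26] reduced this to $O(h\log h\sqrt n)$.

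These guarantees do not improve when the input has much smaller separators. Constant-factor approximations of treewidth in minor-free graphs are known in polynomial time [FHL08, GSTW25]. For planar graphs they are known in time $n\,\mathrm{polylog}\,n$ [GX19] and in time $\mathrm{poly}(k)\,n$ [KT16].

**Question 1.** Can a tree decomposition of a minor-free graph, of width within a constant factor of optimal, be computed in linear time?

**Treewidth in linear time.** For general graphs, the algorithms that are linear in $n$ are exponential in $k$ [Bod96, BDD+16, Kor21]. Fomin et al. [FLS+18] removed the exponential at the price of a factor $\log n$, and asked whether that factor is needed.

**Question 2.** Can a tree decomposition of width $\mathrm{poly}(k)$ be computed in time $\mathrm{poly}(k)\cdot n$?

### 1.1 Our results

One algorithm answers both questions. We work on a word RAM with $\Theta(\log n)$-bit words.

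**Theorem 1.** *Let $G$ be a $K_h$-minor-free graph with $n$ vertices. There is a randomized algorithm that computes a tree decomposition of $G$ of total size $O(n)$ in expected time $\mathrm{poly}(h)\cdot n$. With high probability its width is at most $\mathrm{poly}(h)\cdot(\mathrm{tw}(G)+1)$.*

For any vertex weights, some bag is a balanced separator, and it can be found in linear time. Since $\mathrm{tw}(G)=O(h\sqrt n)$, Theorem 1 strengthens the linear-time separator theorems for every fixed $h$. Our polynomials in $h$ are worse than those of [LS26], and we have not optimized them.

**Corollary 2.** *Given any graph $G$ and an integer $k$, in time $\mathrm{poly}(k)\cdot n$ one can output a tree decomposition of width $\mathrm{poly}(k)$ or report failure. If $\mathrm{tw}(G)\le k$, failure has probability at most $1/3$.*

*Proof.* Report failure if $G$ has more than $kn$ edges. Graphs of treewidth at most $k$ are $K_{k+2}$-minor-free. Run Theorem 1 with $h=k+2$ for ten times its expected running time, and check the output. ∎

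| Class | Reference | Width | Time |
|---|---|---|---|
| General | [Bod96] | $k$ | $2^{O(k^3)}n$ |
| General | [Kor21] | $2k+1$ | $2^{O(k)}n$ |
| General | [FLS+18] | $O(k^2)$ | $O(k^7n\log n)$ |
| General | **This paper** | $\mathrm{poly}(k)$ | $\mathrm{poly}(k)\,n$ |
| Planar | [KT16] | $O(k)$ | $\mathrm{poly}(k)\,n$ |
| Planar | [GX19] | $O(k)$ | $n\,\mathrm{polylog}\,n$ |
| $K_h$-minor-free | [FHL08] | $O(h^2k)$ | $\mathrm{poly}(n)$ |
| $K_h$-minor-free | **This paper** | $\mathrm{poly}(h)\,k$ | $\mathrm{poly}(h)\,n$ |

*Table 1. Tree decompositions of graphs with $n$ vertices and treewidth $k$.*

### 1.2 Technical overview

**Step 1: Finding one cut.** Suppose an unknown cut $S^*$ of size $O(k)$ splits a set of terminals evenly. If we knew two large sets of terminals on different sides of $S^*$, one maximum flow would find a comparable cut.

A flow of value much larger than $k$ mostly avoids $S^*$, so each of its paths is evidence that two terminals lie on the same side. The cut-matching game [KRV09, KKOV07] chains logarithmically many such paths, and the errors add up.

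We use the game only to search for a flow whose paths cross many others. While the paths cross sparsely, their intersection graph has a small separator, which gives the cut player a move. An entropy argument shows that this cannot last. Dense crossings then collect the terminals into polylogarithmically many groups, through chains of *constant* length. After three repetitions, so few groups remain that we can try all choices.

Colliding paths have been used before to force minors and grid-like structures [RW12, KL24, BKL+26, LS26]. Here the collisions are used to locate a cut.

**Step 2: Building the decomposition.** The recursion of Robertson and Seymour [RS95] turns Step 1 into an algorithm with running time $n\,\mathrm{poly}(h\log n)$.

**Step 3: Shrinking the graph.** We first shrink the graph by a large power of $\log n$, replacing small pieces by hyperedges. Treewidth is approximately preserved when the boundaries of the pieces are well linked, an idea used in exact form by Korhonen [Kor25]. The linkedness must hold with certainty, so the pieces are treated by a slower routine that certifies it. The smallest pieces are handled by table lookup, as in [BDD+16].

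## 2 Preliminaries

We assume $4\le h\le n+1$, and logarithms are binary. A $K_h$-minor-free graph with $N$ vertices has at most $dN$ edges, where $d=O(h\sqrt{\log h})$ [Tho84].

**Hypergraphs.** A *hypergraph* $I$ is a bipartite graph whose nodes are *vertices* and *links*. We write $|I|$ for the number of nodes. The *rank* is the largest degree of a link. A *cut* is a set of vertices. The graph $\bar I$ joins two vertices if they share a link, and $k(I)=\mathrm{tw}(\bar I)+1$.

All our hypergraphs are $K_h$-minor-free as bipartite graphs. The input $G$ becomes a hypergraph of rank 2 by subdividing every edge. We use two standard facts.

- For every measure on the vertices and every $t\geq1$, some cut of size at most $t\,k(I)$ leaves at most a $1/t$ fraction of the measure in each component.
- If every measure admits such a cut for $t=2$ of size at most $s$, then $k(I)=O(s)$.

Given a multiset of $q$ nodes called *terminals*, a *$(\lambda,\gamma)$-cut* is a cut $S$ with $|S|\le q/\lambda$ such that every component of $I-S$ misses at least $\gamma q$ terminals.

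**Elimination forests.** An *elimination forest* of $I$ is a rooted forest $F$ on its vertices in which every edge of $\bar I$ joins an ancestor to a descendant. Its *width* is $\max_v|N_{\bar I}(F_v)|+1$, where $F_v$ is the subtree at $v$. Our algorithms return an upper bound on the width together with the forest.

**Lemma 3.** *An elimination forest of $G$ of width at most $w$ can be converted, in linear time, into a tree decomposition with bags of size at most $3w$ and total size $O(n)$.*

*Proof.* Work bottom-up, with each vertex passing a set of at most $w$ vertices to its parent. At $v$, merge the received sets one at a time, and close the merged set as a *block* whenever it has at least $w$ vertices. Pass up the remainder together with $v$, or close it as a root block if $v$ is a root. The parent of any other block closed at $v$ is the block containing $v$.

The bag of a block consists of the block and the outside neighbors of the union of it and its descendants. These neighbors lie in $\{v\}\cup N(F_v)$. There are at most $n/w$ non-root blocks. Each bag is computed from the bags of the children and the edges going up from the block. ∎

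We use the following known results.

**Theorem 4** ([LS26]; for (b) see also [DRSW26]).
*(a) A $K_h$-minor-free graph with $N$ vertices has a $3/4$-balanced separator of size $O(h\log h\sqrt N)$, computable in expected time $\mathrm{poly}(h)N$.*
*(b) An $m$-edge intersection graph of connected subgraphs of a $K_h$-minor-free graph has a $3/4$-balanced separator of size $O(h\log h\sqrt m)$.*

Part (b) is the induced-minor separator theorem. It applies because such graphs exclude the 1-subdivision of $K_h$ as an induced minor [Lee17].

**Theorem 5** (Dong et al. [DGG+22]). *Consider a subgraph-closed class whose $m$-edge graphs have edge-balanced vertex separators of size $O(\sqrt m)$, computable in time $O(m)$. On orientations of these graphs, minimum-cost flow with polynomially bounded integer data takes expected time $m\,\mathrm{polylog}\,m$.*

Our networks arise from a $K_h$-minor-free graph by splitting vertices in two and adding a source and a sink. Subdivide every arc into $h^C$ arcs, for a large constant $C$. An $m$-edge subgraph then contains at most $m/h^C$ complete arcs. Apply Theorem 4(a) to these arcs, modelling weights by one pendant leaf per $h^C$ edges. This meets the hypothesis of Theorem 5 with absolute constants. Hence a vertex-capacitated maximum flow in $I$ takes expected time $|I|\,\mathrm{poly}(h\log|I|)$.

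**Theorem 6** (Orecchia, Sachdeva and Vishnoi [OSV12]). *There are constants $\gamma_0,C_0>0$ such that the following holds for all sufficiently small $\phi$. Suppose a multigraph with $q$ nodes and degrees at most $D$ has a bipartition with both sides of size at least $q/3$ and at most $\phi qD$ crossing edges. Then in near-linear time, with high probability, one finds a bipartition with both sides of size at least $\gamma_0q$ and at most $C_0\sqrt\phi\,qD$ crossing edges.*

This form follows from the conductance version by subdividing every edge and attaching $D$ leaves to every node.

**Theorem 7** ([KPR93, FT03]). *Given $D>0$ and a $K_h$-minor-free graph with edge lengths, in time $N\,\mathrm{poly}(h\log N)$ one can sample a partition into parts of weak diameter at most $D$ that splits each ball of radius $r$ with probability $O(h^2r/D)$.*

**Theorem 8** (Haeupler, Long and Saranurak [HLS24]). *For every fixed $\delta>0$ there is a deterministic data structure for $N$-node undirected graphs with polynomially bounded positive integer lengths. It supports edge insertions, edge deletions and $O_\delta(1)$-approximate distance queries in time $O(N^\delta)$. It reports $O_\delta(1)$-approximate shortest walks in time $O(N^\delta)$ per edge.*

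**Theorem 9** (explicit expanders, with expander pruning [SW19]). *There are constants $\Delta_0,\theta_0,\phi_0>0$ such that for every $q$ one can build in near-linear time a $q$-node graph of maximum degree $\Delta_0$ with the following property. After any $\theta_0q$ edges are deleted, one can find in near-linear time at least $q/2$ nodes that induce a graph of edge expansion at least $\phi_0$.*

## 3 Balanced Cuts from a Cut-Matching Game

**Theorem 10.** *There are $\gamma=1/\mathrm{poly}(h)$ and an algorithm with the following behavior. It takes a hypergraph $I$ with $N$ nodes, an integer $\lambda\ge1$, and $q_0\le\lambda N$ terminals placed on vertices. It runs in expected time $N\,\mathrm{poly}(h\lambda\log N)$. If $q_0/\lambda\ge\mathrm{poly}(h)\,k(I)$, for a suitable polynomial, it finds a $(\lambda,\gamma)$-cut with probability at least $1/2$.*

### 3.1 Flow tests and groupings

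Let $X,X'$ be disjoint sets of at least $x$ terminals each. The *flow test* computes a maximum flow from $X$ to $X'$ in which each terminal sends or receives at most one unit and each vertex has capacity $\lambda$.

Suppose the value is less than $x/2$. A minimum cut consists of a vertex set $S$ with $\lambda|S|<x/2$ and fewer than $x/2$ terminals. No component of $I-S$ contains uncut terminals from both $X$ and $X'$. So $S$ is a $(\lambda,x/(2q_0))$-cut, and we stop and return it.

Otherwise we obtain at least $x/2$ simple paths with distinct end terminals. Each vertex lies on at most $\lambda$ of them, so their total length is $O(\lambda N)$.

Put $\beta=\gamma_0/8$. For the analysis, fix a cut $S^*$ of size $O(k(I))$ such that every component of $I-S^*$ has at most $\beta^3q_0/16$ terminals. The *cost* of a walk is the number of its steps along edges incident with $S^*$. The paths of one flow test have total cost at most $2\lambda|S^*|$.

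A *grouping* consists of $q$ disjoint groups of terminals, all of the same size $s$. Each group has an *anchor* node, and each of the $Q=qs$ grouped terminals has a *leash*, which is a walk to its anchor. The cost $\Xi$ of the grouping is the total cost of its leashes. The algorithm never knows any cost.

**Lemma 11.** *Given a grouping with $q\geq8$, one can obtain, with probability at least $0.9$, either a $(\lambda,\beta Q/q_0)$-cut or a new grouping with*
$$8\le q'\le\mathrm{poly}(h\log q),\qquad Q'\ge\beta Q,\qquad \Xi'\le3\Xi+4\lambda|S^*|.$$
*If each old leash is a concatenation of $O(1)$ subpaths of earlier flow paths, then so is each new leash, and the expected time is $N\,\mathrm{poly}(h\lambda\log N)$.*

We postpone the proof to Section 3.2.

*Proof of Theorem 10.* Start with singleton groups and trivial leashes, and apply Lemma 11 three times. With probability at least $0.7$ we find a cut or reach a grouping with
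$$Q\ge\beta^3q_0,\qquad \Xi\le52\lambda|S^*|,\qquad 8\le q\le(hL)^c.$$
Here $L=\max\{2,\log\log\log(\lambda N)\}$ and $c\geq1$ is an absolute constant.

Put $P=h^{2c}$ and $a=\lceil q/P\rceil\le q/4$. Run the flow test, with $x=as$, on every pair of disjoint sets of $a$ groups. If $L\le h$, then $a=1$ and there are at most $P^2$ tests. Otherwise there are at most $3^q\le3^{L^{2c}}=O(\log(\lambda N))$ tests.

We show that some test returns a cut. The hypothesis on $q_0/\lambda$ lets us assume
$$\Xi+\lambda|S^*|<Q/(2P)\le Q/16 .$$
Call a group *sound* if at least half of its leashes have cost zero. At most $2\Xi/s\le q/8$ groups are unsound.

A sound group anchored in a component of $I-S^*$ has at least $s/2$ terminals there. Each component has at most $Q/16$ terminals, so it holds the anchors of at most $q/8$ sound groups. Hence there are two disjoint sets of at least $q/4$ sound groups such that no component holds anchors from both.

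Take $a$ groups from each set. Every path between their terminals meets $S^*$ or has an end whose leash has positive cost. The flow value is therefore at most $\lambda|S^*|+\Xi<as/2$. The test returns a $(\lambda,\gamma)$-cut with $\gamma=\beta^3/(2P)$. ∎

### 3.2 Proof of Lemma 11

Fix a small constant $\delta_0\in(0,1/2)$ whose binary entropy satisfies $H_2(\delta_0)\le\gamma_0/4$. Set
$$T=\lfloor4\log q/\gamma_0\rfloor+1,\qquad \theta=\frac{\delta_0^2}{2C_0^2T},\qquad u=\left\lfloor\frac{\gamma_0Q}{800\,pT^2}\right\rfloor,$$
where $p=\mathrm{poly}(hT)$ is chosen below. If $u=0$, the given grouping already satisfies the lemma.

A flow path between two grouped terminals extends along their leashes to a walk between two anchors, which we call a *route*. The routes of one flow test have total cost at most $\Xi_1=\Xi+2\lambda|S^*|$. Some routes are *kept*. The kept routes are the edges of a multigraph $\Gamma$ on the groups, initially empty.

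**The algorithm.** For $t=1,\dots,T$:

1. Use Theorem 6 to split the groups into $\mathcal A$ and $\mathcal B$, each with at least $\gamma_0q$ groups, so that at most $\delta_0Q$ kept routes cross. Abort if this fails.
2. Run the flow test between the terminals of $\mathcal A$ and $\mathcal B$. Unless it returns a cut, it gives at least $\gamma_0Q/2$ new routes.
3. Sample every kept route and every new route independently with probability $p/Q$. A new route is *hit* if it shares a node with a sampled route.
4. If at least half of the new routes are hit, stop and regroup. Otherwise keep the new routes that are not hit.

**Three likely events.** Let $J$ be the intersection graph of the kept routes. A new route that meets $j$ of the routes considered in step 3 is kept with probability at most $e^{-jp/Q}$. Since $je^{-jp/Q}\le Q/p$, it adds at most $Q/p$ edges to $J$ in expectation. By Markov's inequality, each of the following holds with probability at least $0.99$ over the whole run:

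- (i) $J$ has at most $100Q^2T/p$ edges;
- (ii) at most $100pT^2$ routes are sampled;
- (iii) the sampled routes have total cost at most $100pT^2\,\Xi_1/Q$.

Assume all three. The algorithm aborts if (ii) fails.

**Step 1 succeeds.** The graph $J$ has at most $QT$ vertices. Applying Theorem 4(b) $\mathrm{poly}(T)$ times, we can delete a set $R$ of routes so that every component of $J-R$ has at most $\theta Q/16$ routes. By (i), $|R|\le\mathrm{poly}(hT)\,Q/\sqrt p$. Choose $p$ so that $|R|\le\theta Q$.

Routes at the same group share its anchor. So every component of $\Gamma-R$ has at most $\theta Q/16$ edges.

Repeatedly delete all edges at a group of degree less than $\theta s$. This deletes at most $\theta Q$ further edges. Each remaining nontrivial component has minimum degree at least $\theta s$, and hence has at most $q/8$ groups.

Thus $\Gamma$ has a bipartition with both sides of size at least $q/3$ and at most $2\theta Q$ crossing edges. Its degrees are at most $sT$. Theorem 6 finds a bipartition with at most $C_0\sqrt{2\theta T}\,Q=\delta_0Q$ crossing edges. By repetition, we may assume that it succeeds in all rounds with probability at least $0.99$.

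**The game stops.** We adapt the entropy argument of [KKOV07]. Fix the course of the algorithm and consider the following auxiliary random walk.

Let $X_0$ be a uniform grouped terminal. In round $t$, let $X_t'$ be uniform in the group of $X_{t-1}$. Let $Z_t$ be the pair of end terminals of the route kept in round $t$ at $X'_t$, or $\{X'_t\}$ if there is no such route. Let $X_t$ be uniform in $Z_t$. All of $X_t$ and $X_t'$ are uniformly distributed.

Each kept route is traversed with probability $1/Q$. So $X_t'$ and $X_0$ lie on different sides of the bipartition of round $t$ with probability at most $\delta_0$. The indicator of this event, together with $Z_t$ and $X_0$, determines $X'_t$. Therefore
$$H(X_t'\mid X_0)\le H(Z_t\mid X_0)+H_2(\delta_0).$$
A round that does not stop keeps at least $\gamma_0Q/4$ routes, so
$$H(X_t\mid X_0)=H(Z_t\mid X_0)+\Pr[|Z_t|=2]\ge H(Z_t\mid X_0)+\gamma_0/2 .$$
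Such a round gains at least $\gamma_0/4$ in conditional entropy, and resampling within a group loses none. The entropy starts at $H(X_1'\mid X_0)=\log s$ and never exceeds $\log s+\log q$. So the game stops within $T$ rounds.

**Regrouping.** At least $\gamma_0Q/4$ new routes are hit. For each of them, record its end terminal in $\mathcal A$ and one position on a sampled route that it meets.

Sort the records along each sampled route, and cut them into blocks of $u$ consecutive records. Discard incomplete blocks. By (ii), this discards at most $100pT^2u\le\gamma_0Q/8$ records. The complete blocks are the new groups, so $Q'\ge\beta Q$ and $8\le q'=O(pT^2)$.

The anchor of a block is its first recorded position. The new leash of a terminal follows its old leash, then its route up to the recorded position, then the sampled route to the anchor.

The first parts cost at most $\Xi$ in total, and the second parts at most $\Xi_1$. Different blocks use disjoint stretches of the sampled routes, each at most $u$ times. By (iii), the third parts cost at most $\Xi_1$. Hence $\Xi'\le\Xi+2\Xi_1=3\Xi+4\lambda|S^*|$.

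**Running time.** Store each leash and route as a list of $O(1)$ subpaths of flow paths. Only the sampled routes are written out, in time $O(N)$ each, and their nodes are marked. One scan of the stored flow paths computes pointers to the next marked node. After that, each new route is tested in time $O(1)$. ∎

## 4 Tree Decompositions in Near-Linear Time

For small pieces we need a routine that never errs. We prove the following in Section 6.

**Theorem 12.** *There is an absolute constant $\gamma_1\in(0,1/4]$ such that the following holds for every fixed $\delta>0$. Given $I$, an integer $\lambda\ge1$ and $q$ terminals placed on links, the algorithm CutOrCore returns one of the following, in expected time $\mathrm{poly}(h\lambda)(|I|+q)^{1+\delta}$:*

1. *a $(\lambda,\gamma_1)$-cut;*
2. *a* core*: a set $Z$ of at least $q/2$ terminals such that, for every cut $R$ and every union $U$ of components of $I-R$,*
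$$\min\{|Z\cap U|,|Z\setminus U|\}\le A|R| .$$

*Here $\lambda\le A=O_\delta(h^2\lambda)$.*

A terminal on a vertex can be moved to a private pendant link. For such terminals, a core proves that $q/\lambda=O(h^2k(I))$. Indeed, for $q\geq6$, some cut of size at most $3k(I)$ leaves a union of components containing between one third and two thirds of $Z$.

**Lemma 13.** *An elimination forest of an $N$-node hypergraph $I$ can be computed*

*(a) in expected time $N\,\mathrm{poly}(h\log(nN))$, with width $\mathrm{poly}(h)k(I)$ with high probability in $n$;*

*(b) in expected time $\mathrm{poly}(h)N^{1+\delta}$, for any fixed $\delta>0$, with width always $\mathrm{poly}(h)k(I)$.*

*Proof.* We first find, for a nonempty vertex set $X$, a cut of size $K'=\mathrm{poly}(h)k(I)$ that leaves at most half of $X$ in each component. As in [FM06], we sample.

Let $\gamma$ be the balance guaranteed by Theorem 10 in case (a), or by Theorem 12 in case (b). Put $\lambda=\lceil12\gamma^{-1}\ln(2N)\rceil$. For $K=1,2,4,\dots$, sample $q=\lambda K$ terminals from $X$.

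Fix a cut that leaves more than $(1-\gamma/2)|X|$ vertices of $X$ in one component. By Chernoff's bound, it is a $(\lambda,\gamma)$-cut with probability at most $e^{-\gamma q/6}\le(2N)^{-2K}$. There are at most $(2N)^K$ cuts of size at most $K$. So with probability at least $3/4$, every $(\lambda,\gamma)$-cut leaves at most $(1-\gamma/2)|X|$ vertices of $X$ in each component. We check this property on any cut returned.

In case (a), make $O(\log(nN))$ attempts for each $K$. In case (b), resample until a cut passes the check or a core is returned; a core moves us to the next $K$. If $K$ reaches the number of vertices, take all vertices. We thus stop with $K\le\mathrm{poly}(h)k(I)$, with high probability in (a) and always in (b). Repeating $O(1/\gamma)$ times on the part of $X$ in the heaviest component gives the required cut.

Now recurse as in [RS95], starting from the components of $I$. Let $C$ be a component that contains a vertex, and let $W=N(C)$. In $I[C\cup W]$, let $S$ be the union of a cut halving $W$ and a cut halving the vertices of $C$. Place the nonempty set $S\cap C$ on a path, and attach below it the forests of the components of $C-S$.

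Each new component has at most $|W|/2+2K'$ neighbors. Hence $|W|\le4K'$ throughout, and the width is at most $6K'$. The recursion has depth $O(\log N)$. Each link belongs to at most one instance at each depth, so the instances at one depth have total size $O(dN)$. ∎

## 5 Tree Decompositions in Linear Time

**Theorem 14.** *Let $I$ have $N$ nodes and rank at most $z^{1/4}$, where $z\geq\max\{2,\log\log N\}$. One can compute a cut $Y$, a $K_h$-minor-free hypergraph $I'$ with vertex set $Y$, and an elimination forest of each component of $I-Y$, such that:*

1. *$|I'|\le\mathrm{poly}(h)N/\sqrt z$, and $I'$ has rank at most $z^9$;*
2. *$k(I')\le\mathrm{poly}(h)k(I)$;*
3. *for every component $C$ of $I-Y$, the set $N(C)$ is a clique of $\bar I'$, and the forest of $C$ has width at most $\mathrm{poly}(h)k(I)$.*

*The expected time is $\mathrm{poly}(h)Nz^\delta$ for any fixed $\delta>0$. If $z\le(\log N)^{1/100}$, it is $\mathrm{poly}(h)N$.*

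We postpone the proof to Section 5.1.

*Proof of Theorem 1.* We may assume that $n$ is large. First, an elimination forest of $I'$ of width $w$ extends to $I$ in linear time. Each clique $N(C)$ lies on a root-to-leaf path, and we attach the forest of $C$ below its deepest vertex. If $N(C)$ is empty, the forest of $C$ stays separate.

The subtree of a vertex of $Y$ gains no new neighbors. The subtree of a vertex of $C$ gains at most $|N(C)|\le w$. So the new width is at most $w+\mathrm{poly}(h)k(I)$.

Apply Theorem 14 to the subdivision of $G$ with $z_1=\lfloor(\log n)^{1/100}\rfloor$. This takes expected time $\mathrm{poly}(h)n$ and leaves $\mathrm{poly}(h)n/\sqrt{z_1}$ nodes.

Apply it again with $z_2=\lceil\log n\rceil^{C}$. Here $C$ is an absolute constant, large enough that $z_1^9\le z_2^{1/4}$ and that $\sqrt{z_2}$ absorbs the polylogarithmic factor in Lemma 13(a). Choose $\delta$ so that $z_2^\delta\le\sqrt{z_1}$. Then the second application also takes expected time $\mathrm{poly}(h)n$.

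The resulting hypergraph $I''$ has at most $\mathrm{poly}(h)n/\sqrt{z_2}$ nodes, and $k(I'')\le\mathrm{poly}(h)(\mathrm{tw}(G)+1)$. Apply Lemma 13(a) to $I''$, extend the forest twice, and finish with Lemma 3. ∎

### 5.1 Proof of Theorem 14

**The initial division.** We first delete $\mathrm{poly}(h)N/z$ nodes so that every component has at most $z^8$ nodes, following Frederickson [Fre87].

Delete the at most $2dN/z$ nodes of degree more than $z$. Using spanning trees, split every component with at least $z$ nodes into connected clusters of between $z$ and $2z^2$ nodes. Contract the clusters, and apply Theorem 4(a) recursively until every piece has at most $z^5$ clusters. The separators contain $O(h\log h)N/z^{3.5}$ clusters, which we delete.

This takes expected time $\mathrm{poly}(h)(N+N\log N/z)$. If $z<\log N$, we first run it with parameter $\lceil\log N\rceil$ and then with $z$ in each component. The total time is then $\mathrm{poly}(h)N$.

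Let $Y$ consist of the deleted vertices and the neighbors of the deleted links. Then $|Y|\le\mathrm{poly}(h)N/z^{3/4}$. Every component of $I-Y$ has at most $z^8$ nodes and at most $z^9$ neighbors.

**Refinement.** We now enlarge $Y$ and create disjoint *regions*. A region is a node set $R$ together with a set $B_R\subseteq Y$. The neighborhood of every final component will lie in some $B_R$, and each region will satisfy:

> (★) For every cut $S^*$, some connected subgraph of $I[R]-S^*$, possibly empty, contains or is adjacent to all but $\mathrm{poly}(h)|S^*\cap R|$ vertices of $B_R$.

Set $\tau=\lfloor8d/\gamma_1\rfloor+1$ and $\lambda=\lceil200d\tau/\gamma_1\rceil$. Initially all components of $I-Y$ are *active*. In each phase we process every active component $C$. Let $b=|N(C)|$.

If $b\le2d$, retire $C$ as a region with $B_C=N(C)$. It satisfies (★) because it is connected.

Otherwise, for each $y\in N(C)$, place one terminal on a link of $C$ adjacent to $y$. Run CutOrCore on $I[C]$. If it returns a cut $S$, add $S$ to $Y$ and make the components of $C-S$ active.

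If it returns a core $Z$, we trim, in the spirit of [SW19]. Put $M=16\lceil A\rceil$ and compute a maximum flow in the following network.

- Each $y\in N(C)$ supplies one unit, which may enter $C$ at any neighbor of $y$.
- Each vertex of $C$ has capacity $M$.
- Each terminal of $Z$ absorbs up to 8 units.

A minimum cut consists of sets $B'\subseteq N(C)$, $S\subseteq C$ and $Z'\subseteq Z$ with $|B'|+M|S|+8|Z'|\le b$. Let $D$ be the union of the components of $C-S$ that contain a terminal of $Z\setminus Z'$. Then $N(D)\subseteq B'\cup S$, and $D$ contains at least $3b/8$ terminals of $Z$.

Add $S$ to $Y$, and retire the region $R=D\cup S$ with $B_R=B'\cup S$. The other components of $C-S$ become active.

**Claim 15.** *The region $R$ satisfies (★).*

*Proof.* We may assume $S^*\subseteq R$. Since $|B_R|\le b$, we may also assume $|S^*|<b/(100A)$.

Every path of the maximum flow crosses the minimum cut exactly once. Consider the parts of the paths from the cut onward. Each vertex of $B'$ sends one path, and each vertex of $S$ sends $M$ paths, through $D$ to $Z$. A vertex lies on at most $M$ of these paths, and a terminal ends at most 8.

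Let $U$ be a union of components of $I[R]-S^*$ with $|Z\cap U|\le|Z|/2$. Then $U\setminus S$ is a union of components of $C-(S^*\cup(S\cap U))$. The core property gives
$$|Z\cap U|\le A\,(|S^*|+|S\cap U|).$$
Each path from $S\cap U$ meets $S^*$ or ends in $U$, so
$$M|S\cap U|\le M|S^*|+8|Z\cap U|.$$
Together these give $|Z\cap U|\le4A|S^*|<b/25$.

Suppose no component of $I[R]-S^*$ had more than $|Z|/2$ terminals of $Z$. Then each would have fewer than $b/25$, and some union would have between $b/25$ and $2b/25\le|Z|/2$. This contradicts the last bound.

So one component contains more than half of $Z$, and the others together contain at most $4A|S^*|$ terminals of $Z$. All but $(M+32A)|S^*|$ of the paths lie in the large component, which proves (★). ∎

**The growth of $Y$.** In both outcomes $|S|\le b/\lambda$, and each new active component misses at least $\gamma_1b$ terminals.

We claim that along a chain $C_0\supset C_1\supset\cdots$ of successive active components, the number of neighbors halves within $\tau$ phases. Let $b=|N(C_0)|$, and suppose $|N(C_j)|>b/2$ for all $j\le\tau$.

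We have $|N(C_j)|\le(1+1/\lambda)^\tau b\le2b$. So the cuts made along the chain have at most $2\tau b/\lambda\le\gamma_1b/4$ vertices in total. Since $C_j$ is connected, each component of $C_j\setminus C_{j+1}$ contains one of these vertices.

The set $C_j\setminus C_{j+1}$ contains the terminals of at least $\gamma_1b/2$ vertices of $N(C_j)$. At least $\gamma_1b/4$ of those vertices lie in $N(C_0)$. Contracting the components of all the sets $C_j\setminus C_{j+1}$ therefore gives a minor with at most $2b$ nodes and at least $\tau\gamma_1b/4>2db$ edges. This is impossible, which proves the claim.

Hence there are at most $9\tau\log z+1$ phases. Next, consider the components of $I-Y$ with more than $2d$ neighbors. Contracting them gives a bipartite minor, and its sparsity shows that
$$\sum_{C:\,|N(C)|>2d}|N(C)|\le2d|Y| .\tag{1}$$
So a phase multiplies $|Y|$ by at most $1+2d/\lambda$. All phases together multiply it by at most $2z^{1/4}$. At the end, $|Y|\le\mathrm{poly}(h)N/\sqrt z$.

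**The hypergraph $I'$.** Keep every final component with more than $2d$ neighbors. By (1), there are at most $|Y|$ of them.

Scan the other components. Keep one if its neighborhood contains a pair of vertices not yet covered in this scan. Each component kept in the scan can be contracted to a new edge on $Y$, so at most $d|Y|$ are kept.

Obtain $I'$ by contracting each kept component to a link and deleting the rest. It is a minor of $I$ and satisfies item 1. Every $N(C)$ is a clique of $\bar I'$. The forests in item 3 come from Lemma 13(b).

For item 2, take any measure on $Y$ and a cut $S^*$ of $I$ of size $O(k(I))$ that halves it. Let $S'$ consist of $S^*\cap Y$ and the exceptional vertices in (★), over all regions. The regions are disjoint, so $|S'|\le\mathrm{poly}(h)|S^*|$.

Two vertices outside $S'$ that share a link of $I'$ lie in a common set $B_R$. By (★), they lie in the same component of $I-S^*$. So $S'$ halves the measure in $I'$, and item 2 follows.

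**Running time.** The scan uses a hash table and takes expected time $\mathrm{poly}(h)N$. The refinement and the forests are computed separately in each initial component. If a component and its incident edges have size $m=O(z^9)$, this takes expected time $\mathrm{poly}(h)m^{1+\delta/9}$. The total is $\mathrm{poly}(h)Nz^\delta$.

If $z\le(\log N)^{1/100}$, an initial component with its neighborhood is described by $O(z^{18})=o(\log N)$ bits. The description can be written in time $O(m)$. We run the computation once for each of the $N^{o(1)}$ descriptions that occur, and copy the result. This is valid because all guarantees above hold for every outcome of the random choices. ∎

## 6 Computing a Cut or a Core

We prove Theorem 12 by routing an expander with multiplicative length updates, in the style of Garg and Könemann [GK07]. Put
$$N=|I|,\qquad \kappa=\lceil Ch^2\lambda\rceil,\qquad H=\lceil N\kappa/q\rceil,\qquad L=\lceil\log H\rceil+1,$$
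where $C$ is a large constant depending on $\delta$. Let $X$ be the graph of Theorem 9 on the terminals.

Each vertex has a length $\ell(v)$, and each edge of $I$ has half the length of its vertex end. We maintain the data structure of Theorem 8, with lengths rounded to powers of two. Let $\sigma=O_\delta(1)$ be the resulting approximation factor.

**The algorithm.** For $i=1,\dots,L$, put $D_i=2^iH$ and do the following.

1. Raise every vertex length to at least $2^i$.
2. For each edge of $X$, estimate the distance between its ends. If the estimate exceeds $D_i/\sigma$, *reject* the edge. Otherwise *accept* it: obtain a walk of length at most $D_i$, and multiply the length of each distinct vertex on it by $1+1/\kappa$.
3. If at least $\theta_0q/2$ edges were rejected in this phase, stop.

In phase $i$, step 1 adds at most $2^iN\le qD_i/\kappa$ to the total length. Each accepted walk adds at most $D_i/\kappa$. Hence after phase $i$,
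$$\sum_v\ell(v)=O(qD_i/\kappa).\tag{2}$$
Lengths stay between $2$ and $2D_L$. So each vertex lies on at most $\kappa\log D_L\le2\kappa L$ accepted walks.

**Case 1: the algorithm stops in phase $i$.** The ends of every edge rejected in this phase are at distance more than $D_i/\sigma^2$. Apply Theorem 7 with this diameter. Let $S$ be the set of vertices that have a neighbor in another part.

All neighbors of $v$ lie within distance $\ell(v)$ of it. By (2), $\mathbb E|S|=O(h^2\sigma^2q/\kappa)\le q/(2\lambda)$. We resample until $|S|\le q/\lambda$.

No component of $I-S$ contains both ends of an edge rejected in this phase. So every component misses at least $\theta_0q/(2\Delta_0)$ terminals. We return $S$, with $\gamma_1=\min\{1/4,\theta_0/(2\Delta_0)\}$.

**Case 2: the algorithm never stops in step 3.** Fewer than $\theta_0q$ edges of $X$ are rejected in more than half of the phases. Delete them, and let $Z$ be the set given by Theorem 9.

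Let $U$ be a union of components of $I-R$, and put $x=\min\{|Z\cap U|,|Z\setminus U|\}$. At least $\phi_0x$ remaining edges join $Z\cap U$ to $Z\setminus U$. Each has at least $L/2$ accepted walks, and all these walks meet $R$. Therefore $\phi_0xL/2\le2\kappa L|R|$. So $Z$ is a core with $A=4\kappa/\phi_0$.

**Running time.** An accepted walk makes at most $H$ visits to vertices, since all lengths in phase $i$ are at least $2^i$. All reported walks together have $O(qLH)=O(L(N\kappa+q))$ edges. Each rounded length changes $O(L)$ times, which causes $O(dNL)$ edge updates. Theorem 8, applied with a smaller exponent, gives the claimed bound. ∎
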